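\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Flat}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Borel structurability and the dimension of Bernoulli shifts of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple Lie group whose symmetric space has dimension $D$ and rank $r$. We show that the orbit equivalence relation of a Bernoulli shift of $\Gamma$ is not structurable by contractible simplicial complexes of dimension less than $D-r$, even modulo a null set. The bound is sharp for $\SL_n(\Z)$, where it equals $n(n-1)/2$, and for torsion-free lattices in rank one. It follows that the geometric dimensions of two free actions of the same group can be arbitrarily far apart. The proof uses entropy and isoperimetry in place of $\ell^2$-Betti numbers.
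\end{abstract}

\section{Introduction}
\label{sec:intro}

A countable Borel equivalence relation is \defn{structurable by $d$-dimensional contractible simplicial complexes} if such a complex can be placed on each of its classes in a Borel way. The case $d=1$ is treeability; see \cite{JKL}. Gaboriau \cite{Gab} proved that each increase of $d$ admits new equivalence relations. Chen \cite{Che} proved that, up to Borel embedding, the degrees of the vertices can be bounded in terms of $d$ alone. There remains the problem of finding the least possible $d$ for a given equivalence relation. In this paper we solve it for the Bernoulli shifts of many lattices in Lie groups.

The \defn{geometric dimension} \cite{Gab} of a free probability measure preserving (p.m.p.)\ action of a countably infinite group $\Gamma$ is the least $d$ such that its orbit equivalence relation, restricted to some invariant conull set, Borel embeds into a relation structurable by $d$-dimensional contractible complexes. It is an invariant of stable orbit equivalence. Its minimum over all free p.m.p.\ actions is the \defn{ergodic dimension} of $\Gamma$. A \defn{Bernoulli shift} is the shift action of $\Gamma$ on $(B,\nu)^\Gamma$, where $(B,\nu)$ is a standard probability space and $\nu$ is not a point mass.

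Apart from obstructions to treeability, the earlier lower bounds for geometric dimension that we know of come from $\ell^2$-Betti numbers of $\Gamma$ and its subgroups \cite{Gab}, \cite{GN}. These bounds treat all free actions alike. Indeed, Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} point out that no group was known to have two free p.m.p.\ actions of different geometric dimensions. For lattices, the $\ell^2$ bounds leave a wide gap. The $\ell^2$-Betti numbers of a lattice vanish outside the middle dimension, and those of $\SL_n(\Z)$ all vanish when $n\ge3$. For the fundamental group of a closed hyperbolic $n$-manifold, the lower bound is about $n/2$, while the upper bound of \cite{CGMT} is $n-1$.

Throughout, $G$ is a nontrivial connected semisimple linear Lie group without compact factors, and $X$ is its symmetric space, of dimension $D$ and rank $r$.

\begin{theorem}
\label{thm:main}
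Every Bernoulli shift of a lattice $\Gamma<G$ has geometric dimension at least $D-r$. The same lower bound holds if the complexes are only required to be acyclic over $\Z/2$.
\end{theorem}

The number $D-r$ is the dimension of the Furstenberg boundary of $G$. It agrees with known upper bounds in many cases. We write $\vcd$ for virtual cohomological dimension.

\begin{corollary}
\label{cor:exact}
Let $\Gamma<G$ be a lattice, and suppose that either
\begin{itemize}
\item[(a)] $\vcd\Gamma=D-r$, or
\item[(b)] $r=1$ and $\Gamma$ is torsion-free.
\end{itemize}
Then every Bernoulli shift of $\Gamma$ has geometric dimension exactly $D-r$, and no free p.m.p.\ action of $\Gamma$ has larger geometric dimension.
\end{corollary}

Condition (a) holds for non-cocompact lattices in rank one, and for arithmetic groups whose $\Q$-rank equals $r$ \cite{BS}. Thus the Bernoulli shifts of $\SL_n(\Z)$ have geometric dimension $n(n-1)/2$, and those of $\mathrm{Sp}_{2g}(\Z)$ have geometric dimension $g^2$. For torsion-free lattices in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$, the values are $n-1$, $2n-1$, $4n-1$ and $15$.

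In case (a) there is also a statement with no null sets.

\begin{corollary}
\label{cor:borel}
Let $\Gamma<G$ be a lattice with $\vcd\Gamma=D-r$, and let $E$ be the orbit equivalence relation on the free part of $2^\Gamma$. Then $E$ Borel embeds into a relation structurable by $(D-r)$-dimensional contractible complexes of bounded degree. It is not Borel reducible to any countable Borel equivalence relation structurable by contractible complexes of smaller dimension.
\end{corollary}

Theorem~\ref{thm:main} does not extend to all free actions. As a result, geometric dimension depends on the action, and by an unbounded amount.

\begin{corollary}
\label{cor:gap}
Let $\Gamma$ be the $k$th power of the figure-eight knot group. Then the Bernoulli shifts of $\Gamma$ have geometric dimension $2k$, while some free p.m.p.\ action of $\Gamma$ has geometric dimension at most $k+1$.
\end{corollary}

Here is the idea of the proof of Theorem~\ref{thm:main}. If the dimension were less than $D-r$, then by Poincar\'e duality every sufficiently sparse random $r$-cycle in $X$ would bound a sparse random chain. This use of duality is a higher-dimensional relative of the one-ended forests in dual graphs of \cite{CGMT}. When the chain is a factor of iid, it can be cut into finite pieces with small boundary. Replacing the pieces by efficient fillings, and repeating, makes the density of the chain comparable to that of the cycle. For a cycle made of widely separated maximal flats this is impossible.

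Two ingredients come from earlier work. The cutting step (Lemma~\ref{lm:sparse}) is a form of Fr\k{a}czyk's theorem \cite{Fra} that sparse factors of iid over exact groups are approximately hyperfinite, which in turn quantifies a theorem of Chifan and Ioana \cite{CI}. The idea of weighting coordinates by the information they carry is his; we include a proof of the version we need. The filling step (Lemma~\ref{lm:fill}) is, for cocompact lattices, the linear isoperimetric inequality for cycles of dimension $r$, asserted by Gromov and proved by Leuzinger \cite{Leu}. We extend it to chains relative to the cusps.

Section~\ref{sec:prelims} contains definitions and standard facts, Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:problems} lists some cases that we leave open.

\section{Preliminaries}
\label{sec:prelims}

All chains and homology groups have coefficients in $\Z/2$. So a cellular chain $c$ is a set of cells, and $|c|$ is its cardinality. A complex is \defn{acyclic} if it has the homology of a point.

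Let $E$ be a countable Borel equivalence relation on $\Omega$. A \defn{model} of $E$ consists of a countable-to-one Borel map $p:Y\to\Omega$ from a standard Borel space and a Borel simplicial complex $S$ on $Y$, such that each simplex lies over a single $E$-class, and the part of $S$ over each class is contractible. We write $S_\omega$ for the part over the class of $\omega$. An \defn{acyclic model} is defined in the same way, with ``acyclic'' in place of ``contractible''.

A structuring by contractible complexes is a model with $p$ the identity. Conversely, take a model of dimension $d\ge1$. Adjoin each $\omega\in\Omega$ as a new vertex over $\omega$, joined by an edge to a vertex of $S_\omega$ chosen by the Lusin--Novikov theorem. This gives a structuring of the relation of lying over the same class, and $E$ embeds into that relation. Together with the next lemma, this shows that geometric dimension is the least dimension of a model on an invariant conull set, which is Gaboriau's original definition.

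\begin{lemma}
\label{lm:pullback}
Let $f:(\Omega',E')\to(\Omega,E)$ be a Borel homomorphism of countable Borel equivalence relations which is either a reduction or injective on each class. If $E$ has a model, or an acyclic model, of dimension at most $d$, then so does $E'$.
\end{lemma}

\begin{proof}
A reduction is injective on some Borel set meeting every class, and a model for the restriction of $E'$ to such a set is a model for $E'$. So suppose that $f$ is injective on each class. By the Feldman--Moore theorem, $E$ is induced by a countable group $\{g_0,g_1,\dotsc\}$. Let $Y'$ be the set of pairs $(\omega',y)$ such that $f(\omega')$ is the first term of $g_0p(y),g_1p(y),\dotsc$ lying in $f([\omega']_{E'})$. Over the class of $\omega'$, the second projection is a bijection from $Y'$ to the vertex set of $S_{f(\omega')}$. Pull back the simplices along these bijections.
\end{proof}

We will use models only through the following consequence.

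\begin{lemma}
\label{lm:homotopy}
Let $\Gamma$ act freely on a countable contractible regular CW-complex $Z$, and freely in a Borel way on $\Omega$. Suppose that the orbit equivalence relation has an acyclic model of dimension less than $d$. Then there is a Borel $\Gamma$-equivariant family of linear maps $h_\omega:C_i(Z)\to C_{i+1}(Z)$ such that $\partial h_\omega+h_\omega\partial=1$ in all degrees $i\ge d$.
\end{lemma}

\begin{proof}
Since $Z$ and $S_\omega$ are acyclic, induction on the degree gives augmentation-preserving chain maps $f_\omega:C_*(Z)\to C_*(S_\omega)$ and $g_\omega:C_*(S_\omega)\to C_*(Z)$, and a chain homotopy $h_\omega$ from the identity to $g_\omega f_\omega$. At each step we must choose, for every pair consisting of $\omega$ and a cell of $Z$ or $S_\omega$, one of countably many finite chains with a given boundary. The group acts freely on these pairs, with a Borel transversal: require the cell of $Z$ to lie in a fixed set of orbit representatives, or $\omega$ to be the image under $p$ of the least vertex of the simplex in a Borel linear order. Make the choices on the transversal by Lusin--Novikov, and extend equivariantly. In degrees $i\ge d$ we have $f_\omega=0$.
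\end{proof}

Let $\Gamma$ act freely on a set $V$ with a finite set $V_0$ of orbit representatives. A \defn{factor of iid} subset of $V$ is a measurable equivariant map from a Bernoulli shift to $2^V$; factor of iid partitions are defined similarly. We always allow the base of the shift to be enlarged by new independent labels. The \defn{density} of a factor of iid subset $W$ is
\[
\dens W:=\sum_{v\in V_0}\Pr(v\in W).
\]
We will use the \defn{mass transport principle}: if an invariant random rule sends nonnegative mass from one such $\Gamma$-set to another, then the expected mass sent by a set of orbit representatives equals the expected mass received by one.

Next we fix our geometric notation. \emph{From here to the end of Section~\ref{sec:mainarg}, $\Gamma$ is a torsion-free lattice which is a product of irreducible lattices in factors of the adjoint group of $G$.} Every lattice in $G$ has a finite-index subgroup of this kind. We give $X$ the metric $d$ coming from the Killing form. The following lemma contains all the reduction theory that we need.

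\begin{lemma}
\label{lm:dilation}
There are a nonempty closed $\Gamma$-invariant cocompact set $X_*\subseteq X$ and $\Gamma$-equivariant maps $T_t:X\to X$ for $t\ge1$, with $T_1$ the identity, such that $T_t$ is $t$-Lipschitz, the path $t\mapsto T_tx$ has speed $d(x,X_*)$, and $d(T_tx,X_*)=t\,d(x,X_*)$.
\end{lemma}

\begin{proof}
The conclusion passes to products, so we may assume that $\Gamma$ is irreducible. If it is cocompact, take $X_*=X$. Otherwise either $r=1$ or $\Gamma$ is arithmetic \cite{Mar}.

In the arithmetic case we use Saper's tilings \cite{Sap}, which provide the following. For a proper parabolic $\Q$-subgroup $P$, write $X=N_P\times Z_P\times A_P$ in horospherical coordinates. Let $A_P^+\subseteq A_P$ be the open cone on which the roots of $A_P$ in $N_P$ exceed $1$. There is a $\Gamma$-invariant cocompact analytic submanifold with corners $X_*$ whose closed boundary faces are indexed by these $P$. The face indexed by $P$ lies in a slice $N_P\times Z_P\times\{a_P\}$, and $X\setminus X_*$ is the locally finite disjoint union of the tiles
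\[
\{(n,z,a_Pa)\mid (n,z,a_P)\text{ is in the face indexed by }P,\ a\in A_P^+\}.
\]
When $r=1$ the same description holds, the tiles being disjoint open horoballs.

Let $T_t$ be the identity on $X_*$, and let it replace $a$ by $a^t$ on each tile. These formulas agree where the closures of tiles meet. In horospherical coordinates the three directions are orthogonal, and the metrics on $Z_P$ and $A_P$ do not depend on the other coordinates. Multiplying the last coordinate by an element of $A_P^+$ contracts the $N_P$ direction \cite[\S4]{Bor}. So the differential of $T_t$ has norm at most $t$ on each tile, and $T_t$ is $t$-Lipschitz. Likewise, the function equal to $\|\log a\|$ on the tiles and to $0$ on $X_*$ is $1$-Lipschitz. Since $s\mapsto(n,z,a_Pa^s)$ is a geodesic of speed $\|\log a\|$, this function is $d(\cdot,X_*)$. The remaining assertions follow.
\end{proof}

By Prasad and Raghunathan \cite{PR}, there is a maximal flat $\Flat\cong\R^r$ in $X$ on which a subgroup $\Lambda\cong\Z^r$ of $\Gamma$ acts cocompactly by translations. Fix $o\in\Flat$. The manifold $X/\Gamma$ is the interior of a compact manifold with possibly empty boundary \cite[Theorem~13.1]{BGS}. Removing a small collar gives a contractible, $\Gamma$-invariant, cocompact smooth submanifold $M\subseteq X$ whose interior contains $X_*$ and $\Flat$.

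Lift a smooth triangulation of $M/\Gamma$ to $M$. A simplicial approximation to $\Flat/\Lambda\to M/\Gamma$ lifts to a $\Lambda$-equivariant simplicial map $g:\Flat\to M$ at bounded distance from the inclusion. We take the triangulation so fine that $g(\Flat)$ misses $\partial M$. From now on, $C$ denotes a positive constant which depends only on these choices and may change from line to line.

A \defn{$j$-chain} will mean a possibly infinite set of $j$-simplices of $M$ not contained in $\partial M$, and $\partial$ will denote the boundary relative to $\partial M$. Let
\[
z_0:=g_*[\Flat],
\]
a $\Lambda$-invariant $r$-cycle. We will also use finite Lipschitz singular chains in $X$, whose ordinary boundary we denote by $\partial_X$. Their areas are counted with multiplicity.

Finally, there is a map $\Phi:\partial M\times[0,\infty)\to X\setminus\inter M$ with $\Phi(y,0)=y$ such that
\begin{equation}
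\label{eq:phi}
\begin{gathered}
\Phi\text{ is $C(1+t)$-Lipschitz on }\sigma\times[0,t]\text{ for each simplex }\sigma\subseteq\partial M,\\
d(\Phi(y,t),y)\le Ct,\qquad d(\Phi(y,t),M)\ge t-1.
\end{gathered}
\end{equation}
Indeed, let $m$ be the maximum of $d(\cdot,X_*)$ on $M$. For $0\le t\le1$, move along the collar to a parallel hypersurface on which $d(\cdot,X_*)\ge m+1$. For $t\ge1$, put $\Phi(y,t):=T_t\Phi(y,1)$. If $\Gamma$ is cocompact then $M=X$, and all terms involving $\Phi$ below are empty.

\section{Proofs}
\label{sec:proofs}

\subsection{Sparse factors of iid}

Given a partition of a set $W$ of vertices of a graph into blocks, its \defn{frontier} is the set of points of $W$ which are adjacent to a point of $W$ in a different block. The next lemma holds for any countable group.

\begin{lemma}
\label{lm:sparse}
Let $\Gamma$ act on a locally finite graph, freely and with finitely many orbits on its vertex set $V$. For every $\varepsilon>0$ there is $\delta>0$ with the following property. Every factor of iid set $W\subseteq V$ with $\dens W\le\delta$ has a factor of iid partition into finite blocks whose frontier has density at most $\varepsilon\dens W$.
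\end{lemma}

\begin{proof}
Code the labels of the shift by independent uniform signs $x_i\in\{\pm1\}$, indexed by $I:=\Gamma\times\mathbb N$. We may assume that $\dens W>0$, and that each event $W_v:=\{v\in W\}$ depends on finitely many signs. Indeed, $W$ can be approximated by a set $W'$ of this kind, with $\dens(W\mathbin{\triangle}W')$ an arbitrarily small fraction of $\dens W$. Given a partition of $W'$, intersect its blocks with $W$ and make the points of $W\setminus W'$ singletons. This adds at most a constant multiple of $\dens(W\setminus W')$ to the density of the frontier.

Use new independent uniform labels to order $I$, and condition on this order for the moment. For a nonempty event $B$ depending on finitely many signs, put
\[
\beta^B_i:=\Ex\bigl[x_i\bigm|B,\ (x_j)_{j<i}\bigr],
\]
or $0$ if the condition is impossible. The vector $\beta^B$ is supported on the coordinates on which $B$ depends. Let $\ell_B:=\log(1/\Pr(B))$. Computing the conditional probability of a string of signs one coordinate at a time, we get
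\begin{equation}
\label{eq:product}
\prod_i(1+\beta^B_ix_i)=e^{\ell_B}\qquad\text{on }B.
\end{equation}

We need two estimates in the $\ell^2$-norm. First, since $\cosh(2\beta)\le e^{2\beta^2}$, the random variable $\exp\sum_i\bigl(2\beta_i^Bx_i-2(\beta_i^B)^2\bigr)$ has expectation at most $1$. By \eqref{eq:product} we have $\sum_i\beta_i^Bx_i\ge\ell_B$ on $B$. So Markov's inequality gives
\begin{equation}
\label{eq:large}
\Pr\bigl(\|\beta^B\|^2\le\ell_B/4\bigm|B\bigr)\le e^{-\ell_B/2}.
\end{equation}
Second, let $B'\subseteq B$ be another such event. The relative entropy of $\Pr(\cdot\mid B')$ with respect to $\Pr(\cdot\mid B)$ is $\log(\Pr(B)/\Pr(B'))$. Expand it by the chain rule, and apply Pinsker's inequality to each sign. This gives
\begin{equation}
\label{eq:close}
\Ex\bigl[\|\beta^{B'}-\beta^B\|^2\bigm|B'\bigr]\le2\log\frac{\Pr(B)}{\Pr(B')}.
\end{equation}

Write $\beta^v:=\beta^{W_v}$. On $W_v$ this vector is nonzero, by \eqref{eq:product} and $\delta<1$. So $m^v_i:=(\beta^v_i)^2/\|\beta^v\|^2$ is a probability vector. Take new independent exponential variables $e_i$ of mean $1$, and define the \defn{center} of $v\in W$ to be the index $i$ minimizing $e_i/m^v_i$. The blocks are the sets of points with a common center. They are finite, because any given sign influences only finitely many events $W_v$.

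For two probability vectors $m,m'$, the probability that both select a given index $i$ in their common support is
\[
\Bigl(\sum_j\max(m_j/m_i,\,m'_j/m'_i)\Bigr)^{-1}\ge\frac{\min(m_i,m_i')}{\sum_j\max(m_j,m'_j)}.
\]
Summing over $i$ shows that they select different indices with probability at most $\|m-m'\|_1$. (This is a standard coupling; see \cite{AS}.) By the Cauchy--Schwarz inequality,
\[
\|m^v-m^w\|_1\le2\,\Bigl\|\frac{\beta^v}{\|\beta^v\|}-\frac{\beta^w}{\|\beta^w\|}\Bigr\|\le\frac{4\,\|\beta^v-\beta^w\|}{\|\beta^v\|}.
\]

Now fix $0<\theta<1$, let $v,w$ be adjacent, and put $B':=W_v\cap W_w$. Suppose that $\Pr(B')\ge\theta\dens W$. Then $\Pr(W_v)$ and $\Pr(W_w)$ are at most $\Pr(B')/\theta$. Applying \eqref{eq:close} twice gives $\Ex[\|\beta^v-\beta^w\|^2\mid B']\le8\log(1/\theta)$. By \eqref{eq:large}, the conditional probability given $B'$ that $\|\beta^v\|^2\le\frac14\log(1/\delta)$ is at most $\sqrt\delta/\theta$. Hence
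\[
\Pr(v,w\text{ have different centers}\mid B')\le\frac{\sqrt\delta}{\theta}+8\sqrt{\frac{8\log(1/\theta)}{\log(1/\delta)}}.
\]
This is at most $\theta$ when $\delta$ is small enough in terms of $\theta$. So, whether or not $\Pr(B')\ge\theta\dens W$, the probability that $v,w$ lie in $W$ and in different blocks is at most $\theta\dens W$. Sum over the finitely many orbits of oriented edges, and take $\theta$ small.
\end{proof}

\subsection{Filling a finite boundary}

\begin{lemma}
\label{lm:fill}
There is a constant $C_1\ge1$ such that for every finite $(r+1)$-chain $b$ there is a finite $(r+1)$-chain $b'$ with $\partial b'=\partial b$ and $|b'|\le C_1|\partial b|$.
\end{lemma}

\begin{proof}
Let $z:=\partial b$, which we may assume is nonzero. Then $\partial_Xb=z+y$ for a finite set $y$ of simplices of $\partial M$. So $\partial_Xz=\partial_Xy$ lies in $\partial M$, and it has at most $(r+1)|z|$ simplices. For $T>0$ consider the Lipschitz cycle
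\[
z_T:=z+\Phi(\partial_Xz\times[0,T])+\Phi(y\times\{T\}).
\]

Fix a regular unit vector $\xi$ tangent to $\Flat$ at $o$, and let $\kappa>0$ be half the least value of $|\alpha(\xi)|$ over the roots $\alpha$. Let $o'$ be a point very far along the ray in direction $\xi$. For $x$ in the compact support of $z_T$, the Weyl chamber valued distance from $x$ to $o'$ differs from that from $o$ to $o'$ by at most $d(x,o)$. So, if $o'$ is far enough, every root has absolute value at least $\kappa$ on the direction of each segment $[x,o']$. Let $c$ be the geodesic cone on $z_T$ with apex $o'$. Then $\partial_Xc=z_T$.

Consider such a segment, of length $s$. The curvature operator on its normal space has a parallel orthonormal eigenbasis, with eigenvalues $-\mu^2$. Here $\mu=0$ for $r-1$ of the basis vectors, and $\mu\ge\kappa$ for the others. Moving a distance $t$ from $x$ toward $o'$ multiplies the corresponding Jacobi fields by
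\[
\frac{s-t}{s}\le1\qquad\text{and}\qquad\frac{\sinh\mu(s-t)}{\sinh\mu s}\le e^{-\kappa t},
\]
respectively. It therefore multiplies all $r$-dimensional normal volumes by at most $e^{-\kappa t}$. Thus the $(r+1)$-dimensional Jacobian of the cone map at $(x,t)$ is at most $e^{-\kappa t}$. The image of $(x,t)$ can lie in $M$ only if $t\ge d(x,M)$. By \eqref{eq:phi},
\begin{align*}
\area(c\cap M)&\le\frac1\kappa\int_{z_T}e^{-\kappa d(x,M)}\\
&\le C|z|+C|z|\int_0^\infty(1+t)^re^{-\kappa t}\,dt+C|y|(1+T)^re^{-\kappa T}.
\end{align*}
For $T$ large enough, this is at most $C|z|$.

It remains to apply the Federer--Fleming deformation \cite{FF}. In a simplex of dimension greater than $r+1$, radial projection to the boundary from a suitable interior point multiplies the area of a given Lipschitz $(r+1)$-chain by at most a constant. Do this in all such simplices of $M$ not contained in $\partial M$, in decreasing order of dimension. Neither $z$ nor the part of $c$ outside $\inter M$ moves. The resulting chain meets $\inter M$ only in the $(r+1)$-skeleton, with area at most $C|z|$ there. It determines a relative cellular chain $b'$ with $\partial b'=z$. Every simplex of $b'$ is covered by the deformed chain, so $|b'|\le C|z|$.
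\end{proof}

\subsection{Filling a flat}

In contrast to finite boundaries, the cycle $z_0$ is very expensive to fill, even locally.

\begin{lemma}
\label{lm:flat}
There is $\kappa>0$ such that the following holds for all sufficiently large $R$ and all $\lambda\in\Lambda$. If $c$ is an $(r+1)$-chain, and $\partial c$ agrees with $z_0$ on the simplices meeting the ball $B(\lambda o,R)$, then at least $e^{\kappa R}$ simplices of $c$ meet this ball.
\end{lemma}

\begin{proof}
We may assume that $\lambda=1$. Let $c_1$ and $z_1$ consist of the simplices of $c$ and $z_0$ which meet $B(o,R)$. Then
\[
\partial_Xc_1=z_1+z_2+y,
\]
where $z_2$ misses $B(o,R)$ and $y$ lies in $\partial M$. Since $z_1$ misses $\partial M$, the chain $\partial_Xy=\partial_Xz_1+\partial_Xz_2$ consists of faces of simplices of $z_2$. So it also misses $B(o,R)$.

Extend $c_1$ into the cusps by putting $\hat c:=c_1+\Phi(y\times[0,R])$. By \eqref{eq:phi},
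\begin{equation}
\label{eq:areaupper}
\area\hat c\le CR^{r+2}|c_1|.
\end{equation}
We have $\partial_X\hat c=z_1+e$, where
\[
e:=z_2+\Phi(\partial_Xy\times[0,R])+\Phi(y\times\{R\}).
\]
If $\Phi(x,t)\in B(o,R')$, then \eqref{eq:phi} gives $t\le R'+1$ and $d(x,o)\le R'+C(R'+1)$. It follows that $e$ misses $B(o,R')$ for $R':=R/C$, with a suitable $C$.

Take an Iwasawa decomposition $G=NAK$ in which $K$ fixes $o$ and $\Flat=Ao$. Let $d_N$ be the intrinsic Riemannian distance on the orbit $No\cong N$. Define
\[
\psi:X\to\R^r\times\R,\qquad\psi(nao):=(\log a,\ d_N(1,n)).
\]
The first component of $\psi$ is $1$-Lipschitz and identifies $\Flat$ with $\R^r$. Let $U\subseteq\R^r$ be the open unit ball. On $\psi^{-1}(U\times\R)$ the metric is uniformly comparable to the product metric on $N\times U$, so $\psi$ is locally $C$-Lipschitz there.

Choose $\xi$ in the Lie algebra of $A$ with $\alpha(\xi)\ge1$ for all positive roots $\alpha$. The map $no\mapsto n\exp(t\xi)o$ contracts lengths in $No$ by a factor of at least $e^t$. Thus $d(o,no)\le2t\|\xi\|+e^{-t}d_N(1,n)$ for all $t\ge0$, and so
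\[
d(o,no)\le C\log(2+d_N(1,n)).
\]
Consequently $\psi^{-1}(U\times(-\infty,\rho])\subseteq B(o,R')$ for $\rho:=e^{R/C}$, with a suitable $C$ and all large $R$.

Consider the straight-line homotopy from $\psi\circ g$ to $\psi|\Flat$, which is the standard inclusion of $\R^r\times\{0\}$. It moves the first component a bounded distance. So the part of its track lying over $U$ is bounded, say of height less than $\rho_0$. For $u\in U$ and $\rho_0<s<\rho$, let $J$ be the vertical segment from $(u,-1)$ to $(u,s)$. The homotopy avoids the endpoints of $J$, so $J$ has mod $2$ intersection number $1$ with $\psi(z_0)$. Moreover $J$ misses $\psi(e)$ and $\psi(z_0\setminus z_1)$. Hence $J$ has intersection number $1$ with the boundary of $\psi(\hat c)$, and so $\psi(\hat c)$ contains an endpoint of $J$. As $\psi$ has nonnegative height, that endpoint is $(u,s)$.

We have shown that $\psi(\hat c)$ covers $U\times(\rho_0,\rho)$. Therefore $\area\hat c\ge(\rho-\rho_0)/C$, and comparison with \eqref{eq:areaupper} proves the lemma.
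\end{proof}

\subsection{The main argument}
\label{sec:mainarg}

We first combine Lemmas~\ref{lm:sparse} and~\ref{lm:fill} into an isoperimetric inequality for random chains, which may be infinite. Join two $(r+1)$-simplices when they share an $r$-face. Let $\delta$ be given by Lemma~\ref{lm:sparse} for this graph and for $\varepsilon:=1/(2(r+2)C_1)$.

\begin{proposition}
\label{prop:compress}
Let $c$ be a factor of iid $(r+1)$-chain with $\dens c\le\delta$ and $\dens\partial c\le\delta/(2C_1)$. For every $\theta>0$ there is a factor of iid $(r+1)$-chain $c'$ with
\[
\partial c'=\partial c\qquad\text{and}\qquad\dens c'\le2C_1\dens\partial c+\theta.
\]
\end{proposition}

\begin{proof}
Partition $c$ into finite blocks $b$ by Lemma~\ref{lm:sparse}. Let $\sigma$ be an $r$-simplex. If the simplices of $c$ containing $\sigma$ all lie in one block, then the number of blocks $b$ with $\sigma\in\partial b$ is $1$ or $0$, according as $\sigma\in\partial c$ or not. Otherwise, each such block contains a frontier simplex having $\sigma$ as a face. Summing over orbit representatives $\sigma$, we obtain
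\[
\sum_\sigma\Ex\,\#\{b\mid\sigma\in\partial b\}\le\dens\partial c+(r+2)\varepsilon\dens c.
\]

For each block $b$, choose $b'$ as in Lemma~\ref{lm:fill}. This can be done equivariantly, since the torsion-free group $\Gamma$ acts freely on nonempty finite chains. Let each $\sigma\in\partial b$ send mass $1/|\partial b|$ to each simplex of $b'$, so that it sends at most $C_1$ for each such block. By mass transport, summing over orbit representatives $\tau$ of $(r+1)$-simplices,
\[
\sum_\tau\Ex\,\#\{b\mid\tau\in b'\}\le C_1\dens\partial c+\tfrac12\dens c.
\]
In particular the sum $c^{(1)}:=\sum_bb'$ is almost surely locally finite. It satisfies $\partial c^{(1)}=\partial c$ and
\[
\dens c^{(1)}\le C_1\dens\partial c+\tfrac12\dens c\le\delta.
\]
So we may repeat the construction. After $k$ steps the density is at most $2C_1\dens\partial c+2^{-k}\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
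Suppose that some Bernoulli shift of a lattice has, on an invariant conull set, an acyclic model of dimension less than $D-r$. This shift is essentially free and is a factor of the shift with base $[0,1]$. The restriction of the latter to a finite-index subgroup is again a Bernoulli shift. By Lemma~\ref{lm:pullback}, we may therefore assume that $\Gamma$ satisfies our standing conventions.

\medskip\noindent\emph{Duality.}
Let $Z$ be the union of the cells dual to the simplices of $M$ not contained in $\partial M$. It is a deformation retract of $M$, so it is a contractible free $\Gamma$-complex. Our $j$-chains are exactly the $(D-j)$-cochains of $Z$, and $\partial$ is the coboundary. Apply Lemma~\ref{lm:homotopy} with $d=D-r$, and let $H=H_\omega$ be the transpose of $h_\omega$. Then $H$ takes $j$-chains to $(j+1)$-chains, and
\begin{equation}
\label{eq:H}
\partial H+H\partial=1\qquad\text{on $r$-chains}.
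\end{equation}

Whether a given simplex $\tau$ belongs to $Hw$ depends only on the intersection of $w$ with a finite random set, namely the set dual to $h_\omega(\tau^*)$. With probability as close to $1$ as we wish, that set lies in a fixed finite set. Since $H0=0$, it follows that
\begin{equation}
\label{eq:cont}
\dens Hw\to0\quad\text{as}\quad\dens w\to0,
\end{equation}
uniformly over factor of iid chains $w$.

\medskip\noindent\emph{A sparse cycle.}
Write $z_0=\sum_{\lambda\in\Lambda}\lambda u$ with $u$ a finite $r$-chain. For $L\ge1$, let
\[
Q_L:=\{0,\dotsc,L-1\}^r\subseteq\Z^r\cong\Lambda,\qquad u_L:=\sum_{\lambda\in Q_L}\lambda u.
\]
Since $z_0$ is a cycle, $|\partial u_L|\le CL^{r-1}$. For $0<\eta<1$, use new labels to choose $\Pi\subseteq\Gamma$, including each element independently with probability $\eta/L^r$. Put
\[
w:=\sum_{\gamma\in\Pi}\gamma u_L,\qquad c:=Hw.
\]
Then $\dens w\le|u|\eta$ and $\dens\partial w\le C\eta/L$. By \eqref{eq:H},
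\[
\partial c=w+H\partial w.
\]

A \defn{mark} is a pair $(\gamma,\lambda)\in\Pi\times Q_L$, and its \defn{location} is $\gamma\lambda o$. The expected number of marks located at $o$ is $\eta$. Fix a large $R$, and call the mark $(\gamma,\lambda)$ \defn{good} if
\begin{itemize}
\item[(i)] $u_L$ agrees with $z_0$ on the simplices meeting $B(\lambda o,R)$;
\item[(ii)] no mark $(\gamma',\lambda')$ with $\gamma'\ne\gamma$ is located within distance $3R$ of $\gamma\lambda o$;
\item[(iii)] no simplex of $H\partial w$ meets $B(\gamma\lambda o,R)$.
\end{itemize}
For a good mark, $\partial c$ agrees with $\gamma z_0$ on the simplices meeting $B(\gamma\lambda o,R)$.

We now choose the parameters. Let $v(R)$ be the number of points of $\Gamma o$ within distance $3R$ of $o$. First choose $\eta$ so small that
\[
\eta\,v(R)\le\tfrac14,\qquad(|u|+1)\eta\le\delta/(2C_1),\qquad\dens c\le\delta\ \text{ for all }L.
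\]
The last condition can be met by \eqref{eq:cont}. By independence, the expected number of marks at $o$ which fail (ii) is at most $\eta^2v(R)\le\eta/4$.

Next let $L\to\infty$. The proportion of $\lambda\in Q_L$ which fail (i) tends to $0$, and $\dens H\partial w\to0$ by \eqref{eq:cont}. At most one mark at $o$ can satisfy (ii). So the expected number of marks at $o$ which satisfy (ii) but fail (iii) is at most the probability that $H\partial w$ meets $B(o,R)$, and this tends to $0$ too. Fix $L$ so large that $\dens H\partial w\le\eta$ and the expected number of good marks at $o$ is at least $\eta/2$.

\medskip\noindent\emph{The contradiction.}
We have $\dens\partial c\le(|u|+1)\eta$. So Proposition~\ref{prop:compress}, with $\theta=\eta$, gives a factor of iid chain $c'$ such that $\partial c'=\partial c$ and
\[
\dens c'\le\bigl(2C_1(|u|+1)+1\bigr)\eta.
\]
Let each good mark send mass $1$ to every simplex of $c'$ which meets the $R$-ball around its location. By Lemma~\ref{lm:flat}, translated by $\gamma$, it sends at least $e^{\kappa R}$ in total. The good marks sending mass to a given simplex are located within distance $3R$ of each other, so by (ii) they have the same first coordinate $\gamma$. Their locations are then distinct points of the Euclidean lattice $\gamma\Lambda o\subseteq\gamma\Flat$, so there are at most $CR^r$ of them. Mass transport gives
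\[
\frac\eta2\,e^{\kappa R}\le CR^r\dens c'\le CR^r\eta.
\]
The constants do not depend on $R$, so this is impossible for large $R$.
\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Corollaries~\ref{cor:exact} and~\ref{cor:borel}]
By Lacoste \cite{Lac}, every lattice $\Gamma<G$ acts with finite stabilizers on a contractible complex $\Theta$ of dimension $\vcd\Gamma$; for $\SL_n(\Z)$ see also \cite{Ash}. We may take $\Theta$ to be countable and simplicial. Given a free Borel action of $\Gamma$ on $\Omega$, let $Y$ be the quotient of $\Omega\times\Theta^{(0)}$ by the diagonal action. Each point of $Y$ has finitely many representatives $(\omega,v)$ with $v$ in a fixed set of orbit representatives. Choosing the least one in a Borel linear order makes $Y$ standard Borel and defines $p:Y\to\Omega$. Over each orbit we have a copy of the vertex set of $\Theta$, and the simplices of $\Theta$ give a model of dimension $\vcd\Gamma$.

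With Theorem~\ref{thm:main}, this proves Corollary~\ref{cor:exact} in case (a), which includes the non-cocompact lattices in case (b). If $\Gamma$ is torsion-free and cocompact, it is the fundamental group of a closed aspherical $D$-manifold. All of its free p.m.p.\ actions then have geometric dimension at most $D-1$ by \cite{CGMT}. This finishes case (b).

For Corollary~\ref{cor:borel}, the model just constructed embeds $E$ into a relation structurable by $(D-r)$-dimensional contractible complexes, and Chen's theorem \cite{Che} bounds the degrees. The last assertion follows from Lemma~\ref{lm:pullback} and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
The figure-eight knot group is a non-cocompact lattice in $\mathrm{PSL}_2(\mathbb C)$ of the form $F_2\rtimes\Z$. So $\Gamma$ is a lattice in $\mathrm{PSL}_2(\mathbb C)^k$, with $D=3k$, $r=k$ and $\vcd\Gamma=2k$. Corollary~\ref{cor:exact} gives the first assertion.

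Let $\Delta\cong F_2^k$ be the kernel of $\Gamma\to\Z^k$, and let $\Theta$ be the universal cover of a finite $k$-dimensional simplicial classifying space for $\Delta$. Lift each $a\in\Z^k$ to $\tilde a\in\Gamma$. Conjugation by $\tilde a$ is realized by a self homotopy equivalence of $\Theta/\Delta$. Let $\Theta_a$ be the universal cover of a triangulated mapping cylinder for it. Thus $\Theta_a$ is contractible and $(k+1)$-dimensional, and its two ends are copies of $\Theta$. An element $\gamma\in\Delta$ acts on these ends as $\gamma$ and as $\tilde a\gamma\tilde a^{-1}$.

Let $\Omega_1$ be a free p.m.p.\ action of $\Z^k$, and let $\Gamma$ act diagonally on $\Omega:=[0,1]^\Gamma\times\Omega_1$. After discarding a null set, the orbit equivalence relation on $\Omega_1$ is hyperfinite \cite{OW}, so it has a Borel treeing, whose edges we orient. Each $\Gamma$-orbit in $\Omega$ is a union of $\Delta$-orbits, indexed by the vertices of one of these trees.

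Put a copy of $\Theta$ over each $\Delta$-orbit, as in the previous proof. For each oriented tree edge $(y,ay)$, insert $\Theta_a$ between the two corresponding copies. To do this, take a point $\omega$ of the $\Delta$-orbit indexed by $y$, and use $\omega$ and $\tilde a\omega$ to identify the two copies with $\Theta$. Changing $\omega$ changes the gluing by a deck transformation of $\Theta_a$, so the construction is well defined and Borel. Over each $\Gamma$-orbit we obtain a tree of contractible complexes glued along contractible subcomplexes. This is a model of dimension $k+1$.
\end{proof}

\subsection{Some remarks}

The rank enters the proof from both sides. Lemma~\ref{lm:fill} needs cycles of dimension at least $r$, since otherwise a large sphere in a flat violates it. The cycle $w$ needs dimension at most $r$, since it is made from pieces of flats. These requirements meet only in dimension $r$, which is dual to $D-r$.

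The hypothesis that the given action is a Bernoulli shift is used only through Lemma~\ref{lm:sparse}. Corollary~\ref{cor:gap} therefore shows that Proposition~\ref{prop:compress} can fail for general invariant random chains. On the other hand, by Lemma~\ref{lm:pullback}, Theorem~\ref{thm:main} holds for every free factor of a Bernoulli shift.

\section{Problems}
\label{sec:problems}

We have not proved a matching upper bound for all lattices. For cocompact lattices of higher rank, such a bound would be a higher-dimensional counterpart of the fixed price theorem of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}.

\begin{problem}
Do the Bernoulli shifts of every lattice $\Gamma<G$ have geometric dimension exactly $D-r$?
\end{problem}

Our lower bound concerns particular actions, and so does not bound the ergodic dimension.

\begin{problem}
Does every free p.m.p.\ action of $\SL_n(\Z)$ have geometric dimension $n(n-1)/2$? In particular, is the ergodic dimension of $\SL_3(\Z)$ equal to $3$?
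\end{problem}

\begin{problem}
For an arbitrary countably infinite group, do the Bernoulli shifts have the largest geometric dimension among all free p.m.p.\ actions?
\end{problem}

\begin{problem}
Let $\Gamma$ be a torsion-free cocompact lattice in rank one. Does the orbit equivalence relation on the free part of $2^\Gamma$ have a model of dimension $D-1$, without discarding a null set?
\end{problem}

\end{document}
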